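# Finiteness of cohomology rings in the symplectic Petrie problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^{2n}$ be a closed symplectic manifold with a nontrivial Hamiltonian circle action and the even Betti numbers of $\mathbb{CP}^n$. We bound $c_1^n[M]$ explicitly in terms of $n$, with no hypothesis on the fixed set. Hence only finitely many even cohomology rings modulo torsion occur in each dimension. When the fixed points are isolated, only finitely many homotopy types occur, and the index of $M$ divides $n$ or $n+1$.

## 1. Introduction

Call a closed connected symplectic manifold $(M^{2n},\omega)$ with a nontrivial Hamiltonian circle action **minimal** if $b_{2j}(M)=1$ for $0\le j\le n$. Tolman [To] proposed the study of these manifolds as a symplectic generalization of Petrie's conjecture. Examples include $\mathbb{CP}^n$, the odd-dimensional quadrics, the Fano threefolds $V_5$ and $V_{22}$, and a ten-dimensional coadjoint orbit of $G_2$. A central problem is to list the possible cohomology rings [LT]. The *index* $k$ of $M$ is the divisibility of $c_1$ modulo torsion.

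The best previous results are these.

* In dimension 6 exactly four rings occur (Tolman [To], McDuff [Mc]).
* In dimension 8 with isolated fixed points, only the ring of $\mathbb{CP}^4$ occurs (Godinho–Sabatini [GS], Jang–Tolman [JT]). Dimension 10 has been treated under further hypotheses [L3].
* With two fixed components, only the rings of $\mathbb{CP}^n$ and the odd quadric occur (Li–Tolman [LT]). Li [L1] treats the corresponding almost minimal case under cohomological hypotheses.
* With isolated fixed points, $k\le n+1$ [Ha] and $k\mid n(n+1)^2/2$ [GS]. If moreover $k=n+1$ or $k=n$, then the ring and the Chern classes are those of $\mathbb{CP}^n$ or of an odd quadric, respectively [Ha, L2].

Minimal manifolds are monotone. Fano varieties of given dimension have bounded volume [KMM], but monotone symplectic manifolds do not (Fine–Panov; see [KSZ]). Konstantis, Sabatini and Zoller [KSZ] recently bounded the volume, in terms of dimension and Euler characteristic, when there is a GKM$_3$ torus action. For minimal circle actions, finiteness of the list of rings was, to my knowledge, open in every dimension $\ge 8$. In dimensions $\ge10$ it was open even for isolated fixed points.

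**Theorem A.** *Put $B=(n+1)^{8n\cdot n!}$. For every minimal $M^{2n}$, the positive integer $c_1^n[M]$ divides $\operatorname{lcm}(1,\dots,B)^{2n}$. In each dimension there are only finitely many possibilities for the ring $H^{\rm ev}(M;\mathbb Z)/\mathrm{torsion}$ together with $c_1$. The minimal manifolds of a given dimension with isolated fixed points have finitely many homotopy types.*

Let $F_0,\dots,F_r$ be the fixed components and put $n_i=\frac12\dim F_i+1$. Let $W_i$ be the multiset of nonzero weights at $F_i$, and $\Gamma_i$ their sum. Let $\Delta_i$ be the multiset containing $\Gamma_i-\Gamma_j$ with multiplicity $n_j$, for each $j\ne i$. For a linear action on $\mathbb{CP}^n$ one has $\Delta_i=(n+1)W_i$. Every minimal action has this form up to finitely many factors.

**Theorem B.** *For each $n$ there is a finite set $\mathcal R_n\subset\mathbb Q_{>0}$ with the following property. For every minimal $M^{2n}$ and every $i$, there is a bijection $W_i\to\Delta_i$, $w\mapsto v$, with all ratios $v/w$ in $\mathcal R_n$.*

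**Theorem C.** *If $M^{2n}$ is minimal with isolated fixed points, then $k$ divides $n$ or $n+1$.*

By [Ha, L2], it follows that for isolated fixed points and $k>(n+1)/2$, the ring and Chern classes are those of $\mathbb{CP}^n$ or of an odd quadric. In particular, the symplectic Petrie conjecture holds in this range. The threshold in this classification is sharp, since $V_5$ and the $G_2$ orbit have $k=(n+1)/2$.

I do not settle the symplectic Petrie conjecture in general, nor prove finiteness of the higher Chern classes. The constant in Theorem A has not been optimized.

**Method.** Equivariant quantum cohomology defines an affine plane curve, and Floer theory produces functions on it with prescribed growth. When a circle element rotates the normal bundle of the minimum by small angles, one of these functions is forced to be a unit. The weights then behave as they do for a linear action, and Dirichlet's theorem supplies enough such elements.

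Related ideas appear in the Floer filtrations of Ritter–Živanović [RZ] and the action–index arguments of Ginzburg–Gürel [GG]. Section 8 uses the Lagrangian property of the spectrum of quantum cohomology, as in Givental–Kim [GK] and Teleman [Te].

## 2. Equivariant cohomology

Coefficients are rational unless stated otherwise. The *degree* of an even class means half its cohomological degree. We write $\{y\}$ for the fractional part of $y$ and $\|y\|$ for its distance to $\mathbb Z$.

Let $S^1=\mathbb R/\mathbb Z$ and let $H$ be the moment map, with positive weights at its minimum. We use three standard facts (see [To, §2]):

* $H$ is a perfect Morse–Bott function.
* $H^*_{S^1}(M)$ is free over $\mathbb Q[t]$, with quotient $H^*(M)$.
* Restriction to the fixed set is an isomorphism after inverting $t$.

Let $x$ be the equivariant first Chern class. At a point of $F_i$ it restricts to $\Gamma_it$, while the equivariant symplectic class restricts to $-H(F_i)t$. Since $b_2=1$, we have $c_1=\lambda[\omega]$ and $\Gamma_i=-\lambda H(F_i)+\text{const}$. Comparing the minimum and the maximum gives $\lambda>0$. So we may assume
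$$[\omega]=c_1,\qquad H(F_i)=-\Gamma_i .$$

**Lemma 2.1.** *The $\Gamma_i$ are distinct, $b_{2j}(F_i)=1$ for $0\le j<n_i$, $\sum n_i=n+1$, and*
$$H^{\rm ev}_{S^1}(M)=\mathbb Q[x,t]/(P_0),\qquad P_0=\prod_i(x-\Gamma_it)^{n_i}.$$

*Proof.* The classes $1,x,\dots,x^n$ form a $\mathbb Q[t]$-basis. Localize and set $t=1$. The algebra $\prod_iH^{\rm ev}(F_i)$ then has dimension $n+1$ and is generated by the single element $([\omega|_{F_i}]+\Gamma_i)_i$. All claims follow. ∎

Order the components so that $\Gamma_0>\dots>\Gamma_r$. Then $F_0$ is the minimum, and $W_i$ and $\Delta_i$ both have $n+1-n_i$ elements. Put
$$\Gamma=\max_i|\Gamma_i|,\qquad \alpha_i(s)=\sum_{w\in W_i}\{sw\},\qquad \mu(s)=\min_i\alpha_i(s).$$

## 3. Input from Floer theory

We need only ordinary Floer theory on closed monotone manifolds.

Let $(E,\Omega)$ be closed and connected with $[\Omega]=c_1(E)$. Let $H$ generate a circle action such that, on each fixed component $F$, the sum of the weights is $-H(F)$. Put $\alpha_F(s)=\sum_w\{sw\}$, summed over the weights at $F$.

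Let $Q$ be $H^{\rm ev}(E)$ with the quantum product, the Novikov variable being set to $1$. For $0\neq a\in Q$, let $\deg a$ be the degree of its top component. This filters the commutative ring $Q$, and the associated graded product is the cup product.

Using a Novikov variable of area $1$ and cohomological degree $2$, identify $Q$ with the homogeneous part of quantum homology containing the unit. Let $c_s(a)$ be the spectral invariant of $a$ for the Hamiltonian $-sH$, with $c_s(0)=-\infty$. Put $U_s(\rho)=\{a\in Q:c_s(a)\le\rho\}$.

**(S1)** Each $U_s(\rho)$ is a subspace, $c_0=\deg$, and $|c_s(a)-c_{s'}(a)|\le|s-s'|\max|H|$ for $a\neq0$.

**(S2)** $c_{s+s'}(ab)\le c_s(a)+c_{s'}(b)$.

**(S3)** If $g$ is Poincaré dual to a fixed component $F$, then $c_s(g)\le\deg g-sH(F)$ for all sufficiently small $|s|$.

**(S4)** For irrational $s$,
$$\dim U_s(\rho)=\sum_F\ \sum_{j\le\rho-\alpha_F(s)}b_{2j}(F).$$

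**(S5)** There is a unit $S\in Q$ with $c_{s+1}(a)=c_s(Sa)$ for all $s$ and $a$.

Properties (S1) and (S2) are standard [MS, §12.4; GG]. Property (S3) holds because spectral invariants of $C^2$-small autonomous Hamiltonians are the classical minimax values [GG, (AS1), (AS7)].

Property (S4) is the Morse–Bott computation of Floer homology. For irrational $s$, the one-periodic orbits are the constant orbits at fixed points, and they are Morse–Bott nondegenerate. The local Floer homology of $F$ is its ordinary homology, shifted in degree [Po]. No orientation twist occurs. Indeed, moving $s$ to a nearby rational number does not change local Floer homology, and the untwisted statement for Hamiltonian diffeomorphisms of finite order is proved in [AS].

With the constant capping, a class in $H^{2j}(F)$ has action $s\sum w$ and homological degree $\dim E-2j+2\sum\lfloor sw\rfloor$. Its Novikov multiple in the degree of the unit therefore has action $j+\alpha_F(s)$. Since $\sum_F\dim H^{\rm ev}(F)=\dim Q$, the action spectral sequence has no differential into or out of this degree. This gives (S4).

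Finally, the circle action induces isomorphisms of Floer complexes that shift the action by a constant. On homology they are multiplication by the invertible Seidel element [Se]. The constant vanishes because, by (S4), $\min_{a\ne0}c_s(a)$ is $1$-periodic. This gives (S5).

## 4. The plane curve

Put $m=(n+1)(2\Gamma+2)$ and let
$$E=M\times_{S^1}S^{2m+1}\longrightarrow\mathbb{CP}^m.$$
For $\kappa>\Gamma$, reducing $M\times\mathbb C^{m+1}$ at the level $H+\pi|\zeta|^2=\kappa$ gives a symplectic form $\Omega_\kappa$ on $E$. It is the direct sum of $\omega$ on the fibres and $(\kappa-H)\omega_{FS}$ on the standard horizontal spaces. We have
$$H^{\rm ev}(E)=\mathbb Q[x,t]/(P_0,t^{m+1}),\qquad [\Omega_\kappa]=x+\kappa t,\qquad c_1(E)=x+(m+1)t.$$

Take $\Omega=\Omega_{m+1}$. The function $H$ descends to $E$ and generates a circle action with fixed components $F_i\times\mathbb{CP}^m$ and weights $W_i$. So Section 3 applies, with $\max|H|=\Gamma$.

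The quantum monomials $x^at^b$ with $a\le n$ and $b\le m$ form a basis of $Q$ adapted to the filtration. Hence there is a unique polynomial
$$P=P_0+(\text{terms of total degree}\le n)$$
with $P(x,t)=0$ in $Q$. Put $A=\mathbb Q[x,t]/(P)$, and let $A_d$ be the image of the polynomials of degree $\le d$. For $d\le m$, the ring homomorphism $A\to Q$ maps $A_d$ isomorphically onto $\{a:\deg a\le d\}$. We identify these spaces.

### Growth at infinity

Let $\mathcal O=\mathbb Q[[t^{-1}]]$ and $z=x/t$. Let $R$ be a factor of $P$, normalized to be monic in $x$. Its top homogeneous part is $\prod(x-\Gamma_it)^{m_i}$ for some $m_i\le n_i$.

The polynomial $\tilde R=t^{-\deg R}R(tz,t)\in\mathcal O[z]$ is monic and reduces to $\prod(z-\Gamma_i)^{m_i}$ modulo $t^{-1}$. By Hensel's lemma,
$$\mathcal O[z]/(\tilde R)=\prod_i\mathcal O_i^R,$$
where $\mathcal O_i^R$ is free over $\mathcal O$ with reduction $\mathbb Q[z]/(z-\Gamma_i)^{m_i}$. For $f\in A$ define
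$$|f|_i^R=\inf\{d\in\mathbb Z:\ f\in t^d\mathcal O_i^R\},$$
using the image of $f$ in $\mathcal O_i^R[t]$. We omit the superscript when $R=P$. Terms with $m_i=0$ are omitted from sums.

**Lemma 4.1.**

1. *For $f\in A$ we have $\deg f=\max_i|f|_i$. If $t^{-d}g$ is a unit of $\mathcal O_i$, then $|fg|_i=|f|_i+d$.*
2. *If $P=RR'$, then $|f|_i^R\le|f|_i$ and $|R'f|_i=\deg R'+|f|_i^R$.*
3. *If $f$ is coprime to $R$, then $\sum m_i|f|_i^R\ge0$. If equality holds, then $f$ is a unit of $\mathbb Q[x,t]/(R)$, and each $t^{-|f|_i^R}f$ is a unit of $\mathcal O_i^R$.*

*Proof.* The first claim of (1) holds because $1,z,\dots,z^n$ is an $\mathcal O$-basis of $\prod\mathcal O_i$. The second is immediate.

For (2), the ring $\mathcal O_i^R$ is a quotient of $\mathcal O_i$. Also, multiplication by $\tilde R'$ embeds $\mathcal O[z]/(\tilde R)$ in $\mathcal O[z]/(\tilde P)$ with torsion-free cokernel, respecting the product decompositions.

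For (3), the determinant of multiplication by $f$ on the free $\mathbb Q[t]$-module $\mathbb Q[x,t]/(R)$ is a nonzero polynomial in $t$. It equals
$$t^{\sum m_i|f|_i^R}\prod_i\det\big(t^{-|f|_i^R}f\text{ on }\mathcal O_i^R\big),$$
and each factor of the product lies in $\mathcal O$. So the exponent is nonnegative. If it is zero, the determinant is a nonzero constant and each factor is a unit of $\mathcal O$. ∎

The next lemma links Floer theory to the curve.

**Lemma 4.2.** *If $|s|\le1$ and $c_s(f)\le n+1$, then $f\in A_{n+1+\Gamma}$ and*
$$|f|_i+s\Gamma_i\le c_s(f)\qquad\text{for all }i.$$

*Proof.* The first claim follows from (S1).

Let $g$ be the Poincaré dual of $F_i\times\mathbb{CP}^m$, of degree $d=n+1-n_i$. For a point $y\in F_i$, its restriction to $\{y\}\times\mathbb{CP}^m$ is $(\prod_{w\in W_i}w)t^d$. So its top homogeneous part does not vanish at $(\Gamma_i,1)$, and $t^{-d}g$ is a unit of $\mathcal O_i$.

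Let $\sigma$ be irrational with $|\sigma|<1/(2\Gamma)$. By (S4), $c_\sigma(g)-d\equiv\sigma\Gamma_j\pmod 1$ for some $j$. By (S1), $|c_\sigma(g)-d|<1/2$, so the congruence is an equality. By continuity, $(c_\sigma(g)-d)/\sigma$ is constant on each side of $0$ in this range. Thus (S3) extends to
$$c_\sigma(g)\le d+\sigma\Gamma_i\qquad\text{for all }|\sigma|<1/(2\Gamma).$$

Put $L=2\Gamma+1$. Our choice of $m$ gives $fg^L\in A_m$. By Lemma 4.1(1) and (S2),
$$|f|_i+Ld=|fg^L|_i\le c_0(fg^L)\le c_s(f)+L\,c_{-s/L}(g)\le c_s(f)+Ld-s\Gamma_i .\qquad∎$$

**Lemma 4.3.** *Every factor $R$ of $P$ satisfies $\sum m_i\Gamma_i=0$.*

*Proof.* By (S5), $c_{\mp1}(S^{\pm1})=c_0(1)=0$. Hence $S^{\pm1}\in A_\Gamma$, and $|S^{\pm1}|_i\le\pm\Gamma_i$ by Lemma 4.2. Since $2\Gamma\le m$, these elements are mutually inverse in $A$, so they are coprime to $R$. Lemma 4.1 now gives $0\le\pm\sum m_i\Gamma_i$. ∎

## 5. Rigidity of small rotations

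**Proposition 5.1.** *Let $s$ be irrational with $\mu=\mu(s)<1/(n+1)$.*

**(a)** *There are $\delta_i\in[-n\mu,\mu]$ with $\delta_i\equiv s\Gamma_i\pmod1$ such that*
$$\sum_{v\in\Delta_i}\{sv\}-\sum_{w\in W_i}\{sw\}=n\delta_i .$$

**(b)** $\mu(-s)\le n\mu$.

**(c)** *$\mu(s+s')\le\mu+\mu(s')$ whenever $s'$ and $s+s'$ are irrational.*

*Proof.* By periodicity we may assume $0<s<1$. By (S4) there is $e\ne0$ with $c_s(e)=\mu$. Lemma 4.2 gives $e\in A$ and $|e|_i\le\mu-s\Gamma_i$.

*Step 1: $e$ is a unit.* Represent $e$ by a polynomial. Write $R'=\gcd(e,P)$, $P=RR'$ and $e=R'f$. Then $\deg R\ge1$ and $f$ is coprime to $R$. By Lemmas 4.1 and 4.3,
$$0\le\sum m_i|f|_i^R=\sum m_i(|e|_i-\deg R')\le(\mu-\deg R')\deg R.$$
So $R'=1$, and $0\le\sum n_i|e|_i\le(n+1)\mu<1$. This sum is an integer, so it vanishes. By Lemma 4.1, $e$ is a unit of $A$ and $|ef|_i=|e|_i+|f|_i$ for all $f\in A$.

Put $\delta_i=|e|_i+s\Gamma_i$. These numbers are distinct because $s$ is irrational. They satisfy $\delta_i\le\mu$ and $\sum n_i\delta_i=0$. Therefore
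$$\mu-1<-n\mu\le\delta_i\le\mu .$$
Since $\alpha_i(s)\equiv s\Gamma_i\pmod 1$ and $\alpha_i(s)\geq\mu$, the number $\iota_i=\alpha_i(s)-\delta_i$ is a nonnegative integer.

*Step 2: the integer intervals $[\iota_i,\iota_i+n_i-1]$ partition $\{0,\dots,n\}$.* We claim that
$$U_s(d+\mu)=eA_d\qquad(0\le d\le n).\tag{1}$$
The inclusion $\supseteq$ follows from (S2). Conversely, an element of $U_s(d+\mu)$ lies in $A$, so it has the form $ef$. Lemma 4.2 gives $|f|_i\le d+\mu-\delta_i<d+1$ for all $i$. Hence $f\in A_d$.

Compare dimensions in (1), using (S4) and writing $y_+=\max(y,0)$:
$$\sum_i\sum_{j=0}^{n_i-1}(d+1-\iota_i-j)_+=\sum_{a=0}^n(d+1-a)_+\qquad(0\le d\le n).$$
By induction on $d$, exactly one pair $(i,j)$ has $\iota_i+j=d$. There are $n+1$ pairs in all, so the intervals form a partition.

*Step 3: the order of the intervals.* We show that
$$\iota_i=\sum_{j:\,\delta_j>\delta_i}n_j.\tag{2}$$
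By (S4), some nonzero element has spectral invariant $\alpha_i(s)=\iota_i+\delta_i$. By (1), it is $ef$ with $\deg f$ exactly $\iota_i$.

If $\delta_j>\delta_i$, Lemma 4.2 gives $|f|_j\le\iota_i+\delta_i-\delta_j<\iota_i$. So $(x-\Gamma_jt)^{n_j}$ divides the top homogeneous part of $f$, which is a nonzero form of degree $\iota_i$. This proves $\ge$ in (2).

Multiply these inequalities by $n_i$ and add them. By Step 2, both sides become $\sum_{i<j}n_in_j$. So equality holds for each $i$.

*Step 4: conclusion.* For $j\neq i$, the fractional part $\{s(\Gamma_i-\Gamma_j)\}$ equals $\delta_i-\delta_j$ if $\delta_j<\delta_i$, and $\delta_i-\delta_j+1$ otherwise. By (2),
$$\sum_{v\in\Delta_i}\{sv\}=(n+1)\delta_i+\iota_i=n\delta_i+\alpha_i(s),$$
which is (a).

If $\delta_i$ is the smallest of the $\delta_j$, then (2) gives $\iota_i=\#W_i$. So $\alpha_i(-s)=\#W_i-\alpha_i(s)=-\delta_i\le n\mu$, which gives (b).

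For (c), choose $e'\ne0$ with $c_{s'}(e')=\mu(s')$. Since $e$ is a unit, $ee'\neq0$ in $Q$. By (S4) and (S2), $\mu(s+s')\le c_{s+s'}(ee')\le\mu+\mu(s')$. ∎

## 6. Diophantine approximation

Put $D=(n+1)^4$ and $\varepsilon=D^{-2\cdot n!}$, so that $B=\varepsilon^{-n}$. We use Dirichlet's theorem: given $l$ real numbers $y_1,\dots,y_l$ and a positive integer $K$, there is an integer $1\le b\le K^l$ with all $\|by_i\|<1/K$.

**Lemma 6.1.** *If $s$ is irrational and $\|sw\|<\varepsilon$ for all $w\in W_0$, then $\mu(s)<n/(n+1)^2$.*

*Proof.* List $W_0$ as $w_1\ge\dots\ge w_c>0$, where $c\le n$. We first find $u\in\mathbb R$ with
$$2\varepsilon\le\{uw_l\}\le n/D\qquad\text{for all }l.\tag{3}$$

For $1\le j\le c$ put $\theta_j=D^{1-2\cdot j!}$ and $K_j=D^{2(j-1)!}$. By Dirichlet's theorem there is $1\le b\le K_j^{j-1}$ such that $u_j=b/(DK_j^{j-1}w_j)$ satisfies
$$\|u_jw_l\|<1/K_j\le\theta_l/D\qquad(l<j).$$
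We also have $\theta_j\le u_jw_j\le1/D$, and $0<u_jw_l\le1/D$ for $l>j$. For $u=\sum u_j$, the number $uw_l$ is therefore congruent modulo $1$ to a number in $[\theta_l/2,\,n/D]$. Since $\theta_l\ge D\varepsilon$, this gives (3).

Perturb $u$ so that $u$ and $s+u$ are irrational and $\varepsilon<\{uw_l\}<n/D+\varepsilon$. Then $\mu(u)$ and $\mu(s+u)$ are both less than $n(n/D+2\varepsilon)\le n/(n+1)^3$. Proposition 5.1(b,c) gives
$$\mu(s)\le\mu(s+u)+\mu(-u)\le\mu(s+u)+n\mu(u)<n/(n+1)^2.\qquad∎$$

Call a positive integer $\ell$ **standard** if, for each $i$ and each sign, $W_i$ and $\Delta_i$ contain equally many multiples of $\ell$ of that sign.

**Proposition 6.2.** *Every positive integer $N$ has a standard divisor $\ell\ge N/B$.*

*Proof.* By Dirichlet's theorem there is $1\le b\le B$ such that $s_0=b/N$ satisfies $\|s_0w\|<\varepsilon$ for all $w\in W_0$. Let $\ell$ be the denominator of $s_0$ in lowest terms. Then $\ell\mid N$ and $\ell\ge N/B$.

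By Lemma 6.1, Proposition 5.1(a) applies to all irrational $s$ near $s_0$, and $\delta_i(s)$ stays in a fixed interval of length $n/(n+1)<1$. So the integer $\delta_i(s)-s\Gamma_i$ is constant near $s_0$. The left side of (a) therefore has no jump at $s_0$.

The jump of $\{sv\}$ at $s_0$ is $-\operatorname{sgn}v$ if $\ell\mid v$, and zero otherwise. Hence, for every $i$,
$$\sum_{w\in W_i,\ \ell\mid w}\operatorname{sgn}w=\sum_{v\in\Delta_i,\ \ell\mid v}\operatorname{sgn}v.\tag{4}$$

It remains to compare the unsigned counts. Let $I\neq\emptyset$ be the set of $i$ for which $\Gamma_i$ lies in a given residue class modulo $\ell$, and put $\nu=\sum_{i\in I}n_i$. For $i\in I$, the multiset $\Delta_i$ contains exactly $\nu-n_i$ multiples of $\ell$.

For $i=\min I$ these are all positive. By (4), $W_i$ then contains at least $\nu-n_i$ multiples of $\ell$. So the component $Y$ of $M^{\mathbb Z/\ell}$ containing $F_i$ has $\frac12\dim Y\ge\nu-1$.

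The representation of $\mathbb Z/\ell$ on $TM$ is constant along $Y$, so $F_j\subset Y$ implies $j\in I$. Since $Y$ is symplectic and $H|_Y$ is perfect,
$$\tfrac12\dim Y+1\le\dim H^{\rm ev}(Y)=\sum_{F_j\subset Y}n_j\le\nu .$$
Thus $Y$ has dimension $2\nu-2$ and contains every $F_j$ with $j\in I$. Each such $W_j$ therefore contains exactly $\nu-n_j$ multiples of $\ell$. Together with (4), this shows that $\ell$ is standard. ∎

## 7. Proofs of Theorems A and B

### Theorem A

Choose generators $e_j$ of $H^{2j}(M;\mathbb Z)/\mathrm{torsion}$ such that $c_1^j=a_je_j$ with $a_j>0$. Then
$$e_ie_j=\frac{a_{i+j}}{a_ia_j}\,e_{i+j}.$$
So $a_i\mid a_j$ for $i\le j$, and Poincaré duality gives $c_1^n[M]=a_n=a_ja_{n-j}$. A bound on $a_n$ therefore leaves finitely many possibilities for the ring and for $c_1$.

Put $d=n_0-1$. Reversing the action if necessary, we may assume $d\le n-d$. Then $a_n\mid a_{n-d}^2$.

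By perfection, every fixed component other than $F_0$ has Morse index at least $2d+2$. So $[F_0]$ generates $H_{2d}(M;\mathbb Z)$, and its Poincaré dual is $e_{n-d}$.

The equivariant dual of $F_0$ has degree $n-d$ and vanishes on all other fixed components. It is therefore a multiple of $\prod_{j>0}(x-\Gamma_jt)^{n_j}$. Comparing the two classes at a point of $F_0$ gives
$$a_{n-d}=\prod_{v\in\Delta_0}v\Big/\prod_{w\in W_0}w .$$

Let $p$ be a prime and put $h=\lfloor\log_pB\rfloor$. For $j>h$, Proposition 6.2 gives a standard power $p^{j'}$ with $j-h\le j'\le j$. Hence
$$\#\{v\in\Delta_0:p^j\mid v\}\le\#\{w\in W_0:p^{j-h}\mid w\}.$$
For $1\le j\le h$ the left side is at most $n$. Summing over $j\geq1$ gives $\operatorname{ord}_p(a_{n-d})\le nh$. So $a_{n-d}$ divides $\operatorname{lcm}(1,\dots,B)^n$, and the bound on $c_1^n[M]$ follows.

Now suppose the fixed points are isolated. Then $M$ is homotopy equivalent to a complex with one cell in each dimension $0,2,\dots,2n$. Let $X_j$ be its $2j$-skeleton. The class $e_1$ gives a rational equivalence $X_j\to\mathbb{CP}^j$. So
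$$\pi_{2j+1}(X_j)\to\pi_{2j+1}(\mathbb{CP}^j)=\mathbb Z$$
has finite kernel. It sends the attaching map of the next cell to the divisibility of $e_1^{j+1}$, up to sign, and this is bounded. By induction on $j$, finitely many homotopy types occur. ∎

### Theorem B

Fix $i$ and a sign, and let $W$ and $\Delta$ consist of the absolute values of the elements of $W_i$ and $\Delta_i$ of that sign. They have the same size, since $1$ is standard.

Suppose the theorem fails. Then there is a sequence of such pairs $(W,\Delta)$ for which the largest numerator or denominator among the ratios tends to infinity, whichever bijections are chosen.

Pass to a subsequence on which the size is constant, and label the elements of $W\sqcup\Delta$. Pass to a further subsequence on which, for all labels $u,v$, the denominator of $v/u$ is either constant or tends to infinity. Write $u\preceq v$ in the first case. This is a preorder.

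Fix $u$ and let $N=\gcd\{v:u\preceq v\}$. Then $u/N$ is bounded. Proposition 6.2 gives a standard $\ell\mid N$ with $u/\ell$ bounded. Far enough along the sequence, $\ell\mid v$ holds exactly when $u\preceq v$.

So each set $\{v:u\preceq v\}$ contains equally many labels from $W$ and from $\Delta$. By descending induction, the same holds for each equivalence class of the preorder. Matching labels within classes gives ratios with bounded numerators and denominators, a contradiction. ∎

## 8. Proof of Theorem C

Now all $n_i=1$, so $P_0$ and $P$ are squarefree. Let $C=\{P=0\}\subset\mathbb C^2$. We will show that $P(x,0)$ has simple roots.

For $q=(q_1,q_2)\in(\mathbb C^*)^2$, let $Q_q$ be the quantum cohomology of $E$ over $\mathbb C$, with a spherical class $\beta$ weighted by $q_1^{x(\beta)}q_2^{t(\beta)}$. The divisor axiom [MS] gives operators $K_\beta$ such that
$$x*=x\cup{}+\sum_{\beta\neq0} x(\beta)\,q^\beta K_\beta,\qquad t*=t\cup{}+\sum_{\beta\neq0} t(\beta)\,q^\beta K_\beta .\tag{5}$$

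*Step 1: a presentation of $Q_{(1,q_2)}$.* An invariant compatible almost complex structure on $M$, together with the standard one on $\mathbb{CP}^m$, defines one on $E$. It is compatible with every $\Omega_\kappa$ for $\kappa>\Gamma$. So each class contributing to the product satisfies $x(\beta)+\kappa t(\beta)\ge0$ for all such $\kappa$. Hence
$$t(\beta)\ge0,\qquad c_1(\beta)\ge(m+1-\Gamma)\,t(\beta).$$

Products of total degree at most $m-\Gamma$ therefore involve only classes with $t(\beta)=0$. The quantum power $t^{m+1}$ involves only classes with $t(\beta)\le1$. By (5), its part with $t(\beta)=0$ is the cup power, which vanishes.

Thus $t^{m+1}=q_2T(x,t)$ when $q_1=1$, where $T$ is a polynomial of degree $\le\Gamma$ independent of $q_2$. Counting dimensions gives
$$Q_{(1,q_2)}=\mathbb C[x,t]/(P,\ t^{m+1}-q_2T).\tag{6}$$

We use a theorem of McDuff and Tolman [MT, Theorem 1.10]: if a Hamiltonian circle action on a closed monotone manifold has a semifree maximal fixed component of real codimension two, then its Seidel element is the class of that component times a Novikov monomial.

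Apply this to the circle acting on $E$ by rotating the coordinate $\zeta_0$, oriented so that $\{\zeta_0=0\}$ is the maximum. This component is dual to $t$, so $t$ is a unit of $Q_{(1,1)}$. By (6), $T$ has no zero on $C\cap\{t=0\}$.

*Step 2: a differential equation on $C$.* Every component of $C$ meets $\{t=0\}$, because $P$ is monic in $x$. So $q_2=t^{m+1}/T$ is a nonconstant rational function on each component.

A general point of $C$ is therefore a reduced point of the spectrum of (6). It extends to a simple joint eigenvalue $(x(q),t(q))$ of the operators (5), holomorphic in nearby $q$.

By (5), $q_2\partial_2(x*)=q_1\partial_1(t*)$, where $\partial_i=\partial/\partial q_i$. Pairing with the left and right joint eigenvectors gives $q_2\partial_2x=q_1\partial_1t$.

The grading gives $t(\lambda q_1,\lambda^{m+1}q_2)=\lambda t(q_1,q_2)$. Hence
$$t=q_1\partial_1t+(m+1)q_2\partial_2t=q_2\partial_2\big(x+(m+1)t\big).$$
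Set $q_1=1$ and substitute $dq_2/q_2=(m+1)\,dt/t-dT/T$. We find that the form
$$\eta=T\,dx+t\,dT$$
vanishes on the smooth part of $C$.

*Step 3: simple roots.* At a point of $C\cap\{t=0\}$ we have $\eta=T\,dx\ne0$. Near this point, $\eta$ defines a nonsingular holomorphic foliation of $\mathbb C^2$ transverse to $\{t=0\}$. Every branch of $C$ through the point is tangent to the foliation, so it equals the unique leaf through that point. Since $P$ is squarefree, $\partial P/\partial x\neq0$ there. So $P(x,0)$ has simple roots.

*Step 4: the index.* A spherical class with $t(\beta)=0$ comes from $\pi_2(M)$, so its Chern number is divisible by $k$. By Step 1, every monomial of $P$ has degree congruent to $n+1$ modulo $k$. The order of vanishing of $P(x,0)$ at $x=0$ is thus congruent to $n+1$ modulo $k$. By Step 3 this order is $0$ or $1$. Hence $k\mid n+1$ or $k\mid n$. ∎
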